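\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\bZ{{\mathbb Z}} \def\bP{{\mathbb P}} \def\bE{{\mathbb E}}
\def\sU{{\cal U}} \def\sT{{\cal T}}
\def\lam{\lambda} \def\al{\alpha} \def\gam{\gamma}
\def\Av{\operatorname{Av}} \def\dist{\operatorname{dist}}
\def\past{\operatorname{past}} \def\hgt{\operatorname{ht}}
\def\net{\operatorname{net}}
\def\proof{{\medskip\noindent {\bf Proof. }}}
\def\qed{{\hfill $\square$ \bigskip}}

\begin{document}

\title{\bf Avalanche durations and boundary exponents for the two dimensional Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the time taken by an avalanche in the stationary Abelian sandpile. In a wedge of $\bZ^2$ with absorbing sides and angle $\al\in\{\pi/2,\pi,3\pi/2,2\pi\}$, and for any starting site, we prove that the radius, size and duration have tail exponents $\pi/\al$, $\pi/(2\al)$ and $4\pi/(5\al)$, and that the dynamical exponent is $5/4$. In the whole plane we prove that an avalanche of large radius $R$ lasts at least $R^{5/4-o(1)}$ steps; the matching upper bound is obtained only up to a factor equal to the number of waves. On $\bZ^d$, $d\ge4$, the duration has tail exponent $1$.
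\end{abstract}

\section{Introduction}

A {\em sandpile} on a finite set $V\subset\bZ^2$ is a map $\eta:V\to\bZ_+$. A site holding four or more grains is {\em unstable}, and {\em topples} by passing one grain to each neighbour. Grains which leave $V$ are lost. Adding grains at random sites, and stabilizing after each addition, gives the Markov chain of Bak, Tang and Wiesenfeld \cite{BTW}. Dhar \cite{Dh} showed that its stationary law $\nu_V$ is uniform on a set of configurations called {\em recurrent}. Majumdar and Dhar \cite{MD} found a bijection between these and the spanning trees of $V$ with wired boundary.

Fix $o\in V$, sample $\eta$ from $\nu_V$, and add a grain at $o$. At each time step we topple every unstable site once. The {\em duration} $T$ of the resulting avalanche is the number of steps needed to reach a stable sandpile. We write $u(x)$ for the number of topplings at $x$, and set
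$$ \Av=\{x:u(x)>0\},\qquad R=\max_{x\in\Av}|x-o|,\qquad S=\sum_x u(x),\qquad N=u(o), $$
with $R=0$ if nothing topples. The avalanche can be rearranged into $N$ {\em waves}, in each of which a site topples at most once \cite{IKP1}.

Two predictions from the physics literature motivate this paper. By comparing $T$ with the length of a branch of the uniform spanning tree (UST), Majumdar and Dhar \cite{MD} argued that $T$ scales like $R^z$, with {\em dynamical exponent} $z=5/4$. Ivashkevich, Ktitarev and Priezzhev \cite{IKP2} considered avalanches started on the boundary at the tip of a wedge of angle $\al$. They derived the laws $s^{-1-\pi/(2\al)}$ for the size and $t^{-1-4\pi/(5\al)}$ for the duration.

The rigorous theory has dealt with radius and size. Hutchcroft \cite{Hu} found their exponents on $\bZ^d$ for $d\ge5$, the case $d=4$ is treated up to logarithms in \cite{HS}, and exponents for $d=3$ are announced in \cite{LLS}. On $\bZ^2$, Bhupatiraju, Hanson and J\'arai \cite{BHJ} proved that
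\begin{equation}\label{e:bhj}
\nu(R>r)\ge r^{-3/4+o(1)},
\end{equation}
where $\nu$ is the infinite volume limit constructed in \cite{AJ}. Bou-Rabee \cite{BR} recently proved that $\nu(R>r)\le C(\log r)^{-a}$ for some $a>0$, so that avalanches are finite. We know of no earlier proof of the wedge exponents, or of a relation between $T$ and $R$ with the exponent $5/4$.

Write $B(x,r)=\{y\in\bZ^2:|y-x|\le r\}$, and call $V$ {\em simply connected} if $V^c$ has no finite component. Our first result compares duration with radius, uniformly in the domain.

\begin{theorem}\label{t:main}
There exist $c,C>0$ such that for every finite simply connected $V\subset\bZ^2$, every $o\in V$, and all $r\ge2$, $\lam\ge1$,
\begin{align}
\nu_V\big(R>r,\ T\le\lam^{-1}r^{5/4}\big)&\le Cr^2e^{-c\lam^{4/11}},\label{e:fast}\\
\nu_V\big(R\le r,\ T>\lam Nr^{5/4}\big)&\le Cr^4e^{-c\lam}.\label{e:slow}
\end{align}
Moreover $N\le C\dist(o,V^c)^2$ for every stable $\eta$.
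\end{theorem}

The bound \eqref{e:fast} involves no assumption on the number of waves. We have not tried to optimize the power of $\lam$.

For $\al\in\{\pi/2,\pi,3\pi/2,2\pi\}$ let $W_\al=\{x\in\bZ^2\setminus\{0\}:0<\arg x<\al\}$. Thus $W_\pi$ is a half plane and $W_{2\pi}$ is a slit plane. The next theorem proves both predictions in these domains, for every starting site. We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants.

\begin{theorem}\label{t:wedge}
Let $o\in W_\al$, let $p=\pi/\al$, and let $\nu$ be any weak limit point of $\nu_{W_\al\cap B(0,L)}$ as $L\to\infty$. Then, with constants depending on $\al$ and $o$, for $r,n\ge1$ and $t\ge2$,
\begin{gather}
\nu(R>r)\asymp r^{-p},\qquad \nu(|\Av|\ge n)\asymp\nu(S\ge n)\asymp n^{-p/2},\label{e:wsize}\\
c\,t^{-4p/5}(\log t)^{-11p/5}\le\nu(T>t)\le C\,t^{-4p/5}(\log t)^{4p/5}.\label{e:wtime}
\end{gather}
Further,
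\begin{equation}\label{e:wz}
\lim_{r\to\infty}\nu\Big(R^{5/4}(\log R)^{-3}\le T\le R^{5/4}(\log R)^{3}\ \Big|\ R>r\Big)=1.
\end{equation}
\end{theorem}

In the whole plane we obtain one half of the prediction of \cite{MD}.

\begin{theorem}\label{t:plane}
For the sandpile measure $\nu$ on $\bZ^2$,
$$ \lim_{r\to\infty}\nu\Big(R^{5/4}(\log R)^{-3}\le T\le NR^{5/4}(\log R)^{2}\ \Big|\ R>r\Big)=1, $$
and $\nu(T>t)\ge t^{-3/5+o(1)}$.
\end{theorem}

So $z\ge5/4$ in the plane, with equality if a typical large avalanche has $N=R^{o(1)}$. We cannot decide whether this is the case, and the upper bound on $z$ in the whole plane remains open. Simulations \cite{TDS} suggest that repeated topplings do affect the scaling there. In high dimensions they do not affect the exponent of the duration.

\begin{theorem}\label{t:high}
Let $d\ge4$, and let $\nu$ be the sandpile measure on $\bZ^d$ \cite{AJ,JR}. There exist $c,C>0$ such that
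$$ c\,t^{-1}\le\nu(T>t)\le C(\log t)^C\,t^{-1},\qquad t\ge2. $$
\end{theorem}

We now describe where the exponent $5/4$ comes from. A single wave, run on its own, spreads along the branches of a spanning tree at unit speed, and a branch of diameter $r$ has about $r^{5/4}$ steps. Running the waves one after another gives \eqref{e:slow}. This reasoning does not give \eqref{e:fast}. In the true dynamics the waves overlap in time, and later ones might push the front faster than any single wave could travel.

We therefore look at the end of the avalanche, and order the sites by the time of their {\em last} toppling. If $\Av$ contains a ball $Q$, this order shows that $T$ is at least the length of a branch crossing $Q$, in a UST read from the final sandpile (Lemma \ref{l:last}). It then remains to show that every large avalanche contains a large ball, and that no ball has a short branch.

For these two steps we use the method of Barlow and Masson \cite{BM2}, who developed it to find the spectral dimension of the UST. They run Wilson's algorithm from finer and finer nets, and so turn estimates for one loop erased walk into comparisons of the intrinsic and Euclidean geometry with stretched exponential errors. Errors of this size are what we need: they survive conditioning on a large avalanche, about which we know only that it has polynomial probability.

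Section \ref{s:rw} contains the random walk estimates. In Section \ref{s:ust} we bound the radius, inradius and height of the tree which describes a wave. Section \ref{s:sand} relates the duration to spanning trees, and the theorems are proved in Section \ref{s:av}. The letters $c,C$ stand for positive constants whose values may vary, while constants with a subscript are fixed.

\section{Simple random walk}\label{s:rw}

Let $X$ be simple random walk on $\bZ^2$, with law $\bP^x$ when started at $x$. Let $g_V(x,y)$ be one quarter of the expected number of visits to $y$ before $X$, started at $x$, leaves $V$. We use the Beurling estimate \cite[Section 6.8]{LL} in the following form. If $1\le a\le b$, and $K$ is a connected set with $\dist(x,K)\le a$ and $K\not\subset B(x,b)$, then
\begin{equation}\label{e:beur}
\bP^x\big(X\text{ leaves }B(x,b)\text{ without having hit }K\big)\le C(a/b)^{1/2}.
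\end{equation}
Fix $C_0\ge2$ so that the right side is at most $1/2$ when $b=C_0a$.

\begin{lemma}\label{l:ring}
Let $\rho\ge1$, and let $K\subset\bZ^2$ have no finite component.\\
(a) The probability that, before hitting $K$, the walk visits $k$ points which are within distance $\rho$ of $K$ and at mutual distances greater than $2C_0\rho$ is at most $2^{1-k}$.\\
(b) If every site of the annulus $\{x:a\le|x-w|\le b\}$ is within distance $\rho$ of $K$, then the probability that the walk crosses this annulus before hitting $K$ is at most $Ce^{-c(b-a)/\rho}$.
\end{lemma}

\proof (a) Let $\tau_0=0$. Let $\sigma_i$ be the first time $n\ge\tau_{i-1}$ with $\dist(X_n,K)\le\rho$, and let $\tau_i$ be the next exit time from $B(X_{\sigma_i},C_0\rho)$. Each of the $k$ points is visited during some interval $[\sigma_i,\tau_i)$, and no interval contains visits to two of them. So the walk avoids $K$ during the first $k-1$ intervals. By \eqref{e:beur} and the strong Markov property this has probability at most $2^{1-k}$.

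(b) A crossing contains at least $(b-a)/(4C_0\rho)-2$ sites of the annulus whose distances from $w$ differ by more than $2C_0\rho$. Now apply (a). \qed

\begin{lemma}\label{l:green}
Let $W=W_\al$, $p=\pi/\al$ and $o\in W$. Then
$$ g_W(o,x)\asymp|x|^{-p}\sin(p\arg x),\qquad x\in W. $$
\end{lemma}

\proof Write $\theta=\arg x$ and $\varphi_q(x)=|x|^{-q}\sin p\theta$, and let $\varphi_q=0$ on $W^c$. The continuum Laplacian of $\varphi_q$ in the wedge is $(q^2-p^2)|x|^{-q-2}\sin p\theta$. The sides of the wedge are lattice lines on which $\sin p\theta$ vanishes. So by Taylor's theorem, at $x\in W$ with $|x|$ large, the discrete and continuum Laplacians of $\varphi_q$ differ by $O(|x|^{-q-4})$. Setting $f_\pm=\varphi_p\pm\varphi_{p+1/2}$, we obtain
$$ \sum_{y\sim x}\big(f_\pm(y)-f_\pm(x)\big)=\pm(p+\tfrac14)|x|^{-p-5/2}\sin p\theta+O(|x|^{-p-4}). $$
Since $\sin p\theta\ge c/|x|$ on $W$, the first term dominates. Hence we can choose $r_0>|o|+3$ so that $f_+$ is subharmonic and $f_-$ is superharmonic on $W\setminus B(0,r_0)$.

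The function $g_W(o,\cdot)$ is bounded, is harmonic on this set, and vanishes on $W^c$. On the finite set $W\cap\{r_0-1\le|x|\le r_0\}$ it is positive, so there $cf_+\le g_W(o,\cdot)\le Cf_-$. The walk leaves $W\setminus B(0,r_0)$ almost surely, so optional stopping extends these inequalities to $W\setminus B(0,r_0)$. The finitely many remaining sites are covered by changing the constants. \qed

\section{Spanning trees and forests}\label{s:ust}

Let $G_V$ be the graph obtained from $\bZ^2$ by identifying $V^c$ to a single vertex $s$, the sink. We write $\kappa(H)$ for the number of spanning trees of a graph $H$, and $H\setminus A$ for $H$ with the vertices in $A$ deleted. Let $\sU_V$ be the UST of $G_V$. The {\em branch} from $x$ is the path in $\sU_V$ from $x$ to $s$, and $\past(Q)$ is the set of sites whose branch meets $Q$.

We use Wilson's algorithm \cite{Wi}, and the following monotonicity \cite[Chapter 10]{LP}. If $V'\subset V$, then $\sU_{V'}$ is stochastically dominated by the restriction of $\sU_V$ to the edges meeting $V'$. The same holds with $\sU_V$ replaced by the UST $\sU$ of $\bZ^2$.

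The next estimates are \cite[Theorem 1.1(a)]{BM2} and \cite[Theorem 5.8]{BM1}. They are stated there in terms of the mean number of steps a loop erased walk takes to reach distance $r$. This mean is comparable to $r^{5/4}$ by Lawler's estimate \cite{La}; see \cite{BCK}.

\begin{theorem}\label{t:bm}
Let $r\ge1$ and $\lam>0$.\\
(a) The probability that $\sU$ contains a path from $0$ to $B(0,r)^c$ with at most $\lam^{-1}r^{5/4}$ edges is at most $Ce^{-c\lam^{2/3}}$.\\
(b) If $V$ is simply connected and lies in a ball of radius $r$, then for each $x\in V$ the probability that the branch from $x$ has more than $\lam r^{5/4}$ edges is at most $Ce^{-c\lam}$.
\end{theorem}

Fix $o\in V$. Let $\mu_V$ be the measure giving mass $1/\kappa(G_V)$ to each spanning forest of $G_V$ with two components, one containing $o$ and the other $s$. We write $\sT$ for the component of $o$, and $\hgt(\sT)$ for the largest distance from $o$ in this tree. By the matrix-tree theorem $\mu_V$ has total mass $g_V(o,o)$, and the normalized measure is generated by Wilson's algorithm with roots $o$ and $s$. The total mass diverges as $V\uparrow\bZ^2$, and the next lemma removes this difficulty.

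\begin{lemma}\label{l:mono}
Let $\tau$ be a tree with vertex set $A$, where $o\in A\subset V'\subset V$. Then $\mu_V(\sT=\tau)\le\mu_{V'}(\sT=\tau)$.
\end{lemma}

\proof Choose an edge $e$ with exactly one endpoint in $A$. Let $F$ be the set of edges which meet $A$ and are not in $\tau\cup\{e\}$. The spanning trees which avoid $F$ consist of $\tau$, $e$ and a spanning tree of $G_V\setminus A$. So
$$ \mu_V(\sT=\tau)=\frac{\kappa(G_V\setminus A)}{\kappa(G_V)}=\bP(\sU_V\cap F=\emptyset). $$
The same identity holds for $V'$, and the event on the right is decreasing. \qed

In the rest of this section $V$ is finite and simply connected. Note that $V\cap B(o,r)$ is then simply connected as well.

\begin{proposition}\label{p:height}
For $r\ge1$ and $\lam>0$,
$$ \mu_V\big(\sT\subset B(o,r),\ \hgt(\sT)>\lam r^{5/4}\big)\le Cr^4e^{-c\lam}. $$
\end{proposition}

\proof By Lemma \ref{l:mono} we can replace $V$ by $V'=V\cap B(o,r)$. Adding an edge which leaves $\sT$ turns the forest into a spanning tree, and each spanning tree arises from at most $|V'|$ forests. If $\hgt(\sT)>\lam r^{5/4}$, this tree has a branch with more than $\frac12\lam r^{5/4}$ edges. By Theorem \ref{t:bm}(b) the left side is therefore at most $C|V'|^2e^{-c\lam}$. \qed

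For $A\subset\bZ^2$ and an integer $\sigma\ge1$ let
$$ \net(A,\sigma)=\{z\in\sigma\bZ^2:\dist(z,A)\le\sigma\}. $$
Every point of $A$ is within distance $\sigma$ of this set. The next proof follows the net construction of \cite[Theorem 3.1]{BM2}, keeping track of one factor of the Green function. A related construction in three dimensions appears in \cite{LLS}.

\begin{proposition}\label{p:radius}
For $r\ge4$,
$$ \mu_V\big(\sT\not\subset B(o,r)\big)\le Cq,\qquad\text{where } q=\max\{g_V(o,y):|y-o|\ge r/4\}. $$
\end{proposition}

\proof Choose $m$ with $2^m\le r/4<2^{m+1}$. For $0\le j\le m$ set
$$ \sigma_j=2^{m-j},\qquad a_j=r-2^{-j/2}r/2,\qquad D_j=\net\big(\{x:a_j\le|x-o|\le r+1\},\sigma_j\big). $$
Then $|D_j|\le C4^j$, and every $z\in D_j$ satisfies $|z-o|\ge a_j-\sigma_j\ge r/4$. If $\sT\not\subset B(o,r)$ then $\sT$ meets $D_m$. So one of the events
$$ E_j=\{\sT\cap D_j\ne\emptyset,\ \sT\cap D_i=\emptyset\text{ for all }i<j\} $$
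occurs. A walk started at distance at least $r/4$ from $o$ hits $o$ before $V^c$ with probability at most $q/g_V(o,o)$. Hence $\mu_V(E_j)\le C4^jq$ for every $j$.

We improve this when $j$ is large enough that $a_j-\sigma_j>a_{j-1}$. Run Wilson's algorithm from the points of $D_0,\dots,D_{j-1}$, and suppose that none of these paths ends at $o$. Their union $K$ with $V^c$ contains $D_{j-1}$ and has no finite component. Given $K$, the probability that $z\in D_j$ lies in $\sT$ is the probability that a walk from $z$ hits $o$ before $K$.

Such a walk must first cross the annulus $\{a_{j-1}\le|x-o|\le a_j-\sigma_j\}$, every site of which is within $\sigma_{j-1}$ of $K$. By Lemma \ref{l:ring}(b) it does so with probability at most $C\exp(-c2^{j/2})$. When it first enters $B(o,a_{j-1})$ it is still at distance at least $r/4$ from $o$. So the strong Markov property gives
$$ \mu_V(E_j)\le C4^j\exp(-c2^{j/2})\,q, $$
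and we sum over $j$. \qed

We next show that if $\sT$ is long then it contains a large ball. The argument is a version of \cite[Proposition 3.2 and Theorem 3.4]{BM2}, and begins with a single attempt at filling a ball.

\begin{lemma}\label{l:fill}
There exists $\theta_0\in(0,1)$ with the following property. Let $\rho\ge1$, and let $\gam$ be a connected set with $w\in\gam$ and $\gam\not\subset B(w,\rho)$. Then there is a list of sites of $B(w,\rho)$, containing all of $B(w,\theta_0\rho)$, such that with probability at least $1/2$ no walk leaves $B(w,\rho)$ when Wilson's algorithm with root $\gam$ is run from this list.
\end{lemma}

\proof Let $\theta\le1/6$ and $a=\theta\rho$. If $a<1$ we list only $w$. Otherwise choose $m$ with $2^m\le a<2^{m+1}$, and for $0\le j\le m$ set
$$ \sigma_j=2^{m-j},\qquad A_j=B\big(w,(1+2^{-j/2})a\big),\qquad D_j=\net(A_j,\sigma_j). $$
List $D_0,\dots,D_m$ in this order. We have $|D_j|\le C4^j$, $D_j\subset B(w,3a)$ and $B(w,a)\subset D_m$. By \eqref{e:beur} with $b=\rho/2$, each walk leaves $B(w,\rho)$ with probability at most $C\theta^{1/2}$.

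Now consider a walk from $D_j$, where $j\ge1$, and suppose that no earlier walk has left $B(w,\rho)$. The union of $B(w,\rho)^c$ with the set built so far is connected, and comes within $\sigma_{j-1}$ of every site of $A_{j-1}$. The walk starts within $\sigma_j$ of $A_j$. So by Lemma \ref{l:ring}(b) it leaves $A_{j-1}$ with probability at most $C\exp(-c2^{j/2})$. The probability that some walk leaves $B(w,\rho)$ is therefore at most
$$ C\sum_{j\ge0}4^j\min\big\{\theta^{1/2},\exp(-c2^{j/2})\big\}, $$
which tends to $0$ with $\theta$. \qed

\begin{proposition}\label{p:ball}
Let $c_1=\theta_0/(8C_0)$, $r\ge2$, and let $k\ge1$ be an integer. Let $E$ be the event that $\sT\not\subset B(o,r)$, that $\sT\subset B(o,r^2)$, and that $\sT$ contains none of the balls $B(w,c_1r/k)$ with $w\in B(o,r)$. Then
$$ \mu_V(E)\le Cr^22^{-k}. $$
\end{proposition}

\proof Let $\rho=r/(8C_0k)$. We can assume that $\rho\ge1$, since otherwise $B(o,c_1r/k)=\{o\}$ and $E$ is empty. By Lemma \ref{l:mono} we can replace $V$ by $V'=V\cap B(o,r^2)$, for which the total mass is at most $C\log r$. On $E$ the tree $\sT$ contains one of the $O(r)$ sites $x$ with $r<|x-o|\le r+1$. So it is enough to prove that, under the normalized measure,
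\begin{equation}\label{e:onex}
\bP(E,\ x\in\sT)\le3\cdot2^{-k}
\end{equation}
for each such $x$.

Start Wilson's algorithm at $x$, and suppose that the first path $\gam$ ends at $o$. Using a fixed rule, choose $w_1,\dots,w_{2k}\in\gam$ with
$$ \frac{ir}{2k}-1<|w_i-o|\le\frac{ir}{2k}. $$
These points are more than $2C_0\rho$ apart, and the walk visited all of them before leaving $V'$. By Lemma \ref{l:ring}(a), the probability that $\gam$ ends at $o$ and that $k$ of the $w_i$ are within distance $\rho$ of $(V')^c$ is at most $2^{1-k}$.

In the remaining case at least $k$ of the disjoint balls $B(w_i,\rho)$ lie in $V'$. Given $\gam$, generate the rest of the forest from independent stacks of arrows, one stack at each site of $V'\setminus\gam$. The forest obtained does not depend on the order in which the walks are started \cite{Wi}. For each of these $k$ balls, let $F_i$ be the event that no walk leaves $B(w_i,\rho)$ if we begin with the list given by Lemma \ref{l:fill}.

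The event $F_i$ has probability at least $1/2$, and depends only on the stacks in $B(w_i,\rho)$. So the $F_i$ are independent. On $F_i$ every site of $B(w_i,\theta_0\rho)$ is joined to $\gam$, and so $E$ fails. This case therefore contributes at most $2^{-k}$, which proves \eqref{e:onex}. \qed

\section{Sandpiles}\label{s:sand}

We need sandpiles on a general finite multigraph $H$ with a sink. Write $\deg(x,F)$ for the number of edges from $x$ to $F$. A configuration $\eta$ is {\em stable} if $0\le\eta(x)<\deg(x)$ at each non-sink vertex. A nonempty set $F$ of non-sink vertices is {\em forbidden} if $\eta(x)<\deg(x,F)$ for all $x\in F$. The recurrent configurations are the stable ones with no forbidden set; see \cite{Dh,HLM}.

Given a set $U_0$, we {\em burn} it by setting
\begin{equation}\label{e:burn}
U_{n+1}=\{x\in U_n:\eta(x)<\deg(x,U_n)\},
\end{equation}
and call $\min\{n:x\notin U_n\}$ the burning time of $x$. Take $U_0$ to be all the non-sink vertices. The bijection of \cite{MD} between recurrent configurations and spanning trees of $H$ then sends the burning time of each vertex to its distance from the sink in the tree. (If $H$ is disconnected there are no objects of either kind.)

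We return to $G_V$, and write $\eta'$ for the stable sandpile at the end of the avalanche. By \cite{Dh}, $\eta'$ has law $\nu_V$ if $\eta$ does, and
\begin{equation}\label{e:dhar}
\bE_{\nu_V}u(x)=g_V(o,x).
\end{equation}

Let $Q\subset V$ be nonempty. Call $P$ {\em blocked} if $Q\subset P\subset V$ and $\eta(x)<\deg(x,P)$ for all $x\in P\setminus Q$. A union of blocked sets is blocked, so there is a largest one, $P_Q(\eta)$. For $x\in P_Q(\eta)$ let $b_Q(x,\eta)$ be the burning time of $x$ when $U_0=P_Q(\eta)$. The next lemma is contained in the two-phase burning of J\'arai and Werning \cite{JW}. We give a proof because we need the burning times.

\begin{lemma}\label{l:held}
Under $\nu_V$, the pair $(P_Q,b_Q)$ has the law of $(\past(Q),b)$ in $\sU_V$, where $b(x)$ is the number of steps the branch from $x$ takes to leave $\past(Q)$.
\end{lemma}

\proof Fix $P$ with $Q\subset P\subset V$. Let $H_P$ be the graph on $P$ and a sink which has all the lattice edges inside $P$, and one edge to the sink for each lattice edge from $Q$ to $P^c$. A spanning tree of $G_V$ has $\past(Q)=P$ exactly when it splits into a spanning tree of $H_P$ and a spanning tree of $G_V\setminus P$. In this case $b$ is the distance to the sink in the first of these trees.

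We claim that $\eta$ is recurrent with $P_Q(\eta)=P$ if and only if

\smallskip
(i) $\eta|_P$ is recurrent on $H_P$, and

(ii) $\zeta=\eta-\deg(\cdot,P)$ is recurrent on $G_V\setminus P$.

\smallskip\noindent
Suppose that $\eta$ is recurrent and $P_Q(\eta)=P$. Since $P$ is blocked, $\eta|_P$ is stable on $H_P$, and it has no forbidden set, so (i) holds. If $F\subset V\setminus P$ were nonempty with $\zeta<\deg(\cdot,F)$ on $F$, then $P\cup F$ would be blocked. So there is no such $F$. Taking $F$ to be a single site shows that $\zeta\ge0$, and (ii) follows.

Conversely, (i) and (ii) imply that $\eta$ is stable and that $P$ is blocked. If $P'\supset P$ is blocked then $P'\setminus P$ is empty or forbidden for $\zeta$, so $P'=P$. If $F$ were forbidden for $\eta$ then $P\cup F$ would be blocked, so $F\subset P$, contrary to (i). This proves the claim.

Thus $P_Q$ has the law of $\past(Q)$, and given $P_Q=P$ the configuration $\eta|_P$ is uniform among the recurrent configurations on $H_P$. Now apply the bijection of \cite{MD} to $H_P$. \qed

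The following deterministic lemma is the link between duration and the final sandpile. Ordering sites by their last toppling is a classical way to rule out forbidden sets; see for example \cite{HLM}. Here we use it to bound burning times.

\begin{lemma}\label{l:last}
Let $\eta$ be recurrent, and suppose that $Q\subset\Av$. Then $P_Q(\eta')\subset\Av$, and
$$ T\ge b_Q(x,\eta')\qquad\text{for every }x\in P_Q(\eta'). $$
\end{lemma}

\proof Write $P=P_Q(\eta')$ and $F=P\setminus\Av$. A site $x\in F$ never topples, and receives a grain from each neighbour in $P\setminus F$. As $x\notin Q$,
$$ \eta(x)+\deg(x,P\setminus F)\le\eta'(x)<\deg(x,P). $$
So $\eta<\deg(\cdot,F)$ on $F$. Since $\eta$ has no forbidden set, $F$ is empty.

Let $\ell(x)$ be the last step at which $x$ topples, with $\ell(x)=0$ if $x\notin\Av$. A site $x\in\Av$ keeps every grain it receives at step $\ell(x)$ or later. Hence
\begin{equation}\label{e:keep}
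\eta'(x)\ge|\{y\sim x:\ell(y)\ge\ell(x)\}|.
\end{equation}
Burn $U_0=P$ in $\eta'$. We show by induction that $\ell>n$ on $U_n$. This holds for $n=0$, because $P\subset\Av$. Suppose it holds for $n$, and let $x\in U_n$ have $\ell(x)=n+1$. Every $y\in U_n$ has $\ell(y)\ge\ell(x)$, so \eqref{e:keep} gives $\eta'(x)\ge\deg(x,U_n)$, and $x\notin U_{n+1}$. This completes the induction, and so $b_Q(x,\eta')\le\ell(x)\le T$. \qed

We now recall the waves of \cite{IKP1}. If $o$ is unstable, topple it once, and then at each later step topple all unstable sites other than $o$, until there are none. No site topples twice in this procedure. Repeat it for as long as $o$ is unstable. This gives $N$ waves. Let $A_j$ be the set toppled in the $j$th wave and $T_j$ the number of steps it takes. By the Abelian property $u=\sum_j{\bf 1}_{A_j}$, and in particular $u\le N$.

\begin{lemma}\label{l:waves}
We have $T\le T_1+\dots+T_N$. For every nonnegative function $f$,
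\begin{equation}\label{e:waves}
\bE_{\nu_V}\sum_{j=1}^Nf(A_j,T_j)\le\int f\big(\sT,1+\hgt(\sT)\big)\,d\mu_V,
\end{equation}
where on the right $\sT$ is identified with its vertex set.
\end{lemma}

\proof Let $u_n$ count the topplings in the first $n$ steps of the true dynamics, and let $v_n$ do the same when the waves are run in succession. Suppose that $v_n\le u_n$ and $v_n(x)=u_n(x)$. Then $x$ holds at least as many grains in the true dynamics, so it topples there if it does in the other. By induction $v_n\le u_n$ for all $n$. At time $T_1+\dots+T_N$ we have $v_n=u$, so the true dynamics has also finished.

Let $\xi$ be the sandpile just before the $j$th wave, restricted to $V\setminus\{o\}$. It has no forbidden set, and it determines the pair $(\eta,j)$; see \cite{IKP1} and \cite[Lemma 2.7]{BHJ}. Suppose that $A_j=A$. Outside $A$ we have $\xi\le3-\deg(\cdot,A)$, so $\xi$ is recurrent on $G_V\setminus A$.

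On $A\setminus\{o\}$ put $\zeta=\xi-4+\deg(\cdot,A)$. A site $x$ becomes unstable when $\zeta(x)$ is at least the number of its neighbours in $A$ which have not yet toppled. So the wave is the burning \eqref{e:burn} of $\zeta$ on the graph induced by $A$, with sink $o$. Thus $\zeta$ is recurrent on this graph, and corresponds to a spanning tree of $A$ of height $T_j-1$. We have constructed an injection from the pairs $(\eta,j)$ to the two-component forests, and \eqref{e:waves} follows. \qed

\begin{lemma}\label{l:N}
If $V$ is simply connected and $h=\dist(o,V^c)$, then $N\le Ch^2$.
\end{lemma}

\proof Set $u=0$ on $V^c$ and $w=N-u$. Then $w\ge0$, $w(o)=0$, and $w=N$ on $V^c$. For $x\in V$, counting the grains at $x$ gives
$$ \tfrac14\sum_{y\sim x}w(y)-w(x)=\tfrac14\big(\eta(x)+{\bf 1}_{\{x=o\}}-\eta'(x)\big)\le1. $$
Let $\tau$ be the exit time of $X$ from $V\cap B(o,C_0h)$. By \eqref{e:beur}, $\bP^o(X_\tau\notin V)\ge1/2$. Optional stopping now gives $N/2\le\bE^ow(X_\tau)\le\bE^o\tau\le Ch^2$. \qed

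\section{Avalanche estimates}\label{s:av}

We now combine the results of Sections \ref{s:ust} and \ref{s:sand}. Since activity spreads by at most one lattice spacing per step, we always have $R\le T$.

\medskip\noindent{\bf Proof of Theorem \ref{t:main}. }
The bound on $N$ is Lemma \ref{l:N}. On the event in \eqref{e:slow}, Lemma \ref{l:waves} gives a wave with $A_j\subset B(o,r)$ and $T_j>\lam r^{5/4}$. Then $T_j-1>\frac12\lam r^{5/4}$, so \eqref{e:slow} follows from \eqref{e:waves} and Proposition \ref{p:height}.

To prove \eqref{e:fast}, set
$$ t=\lam^{-1}r^{5/4},\qquad k=\lceil\lam^{4/11}\rceil,\qquad\rho=c_1r/k. $$
The event is empty unless $\lam\le r^{1/4}$. So, by increasing $C$, we can assume that $r$ is large enough that $\rho\ge2$. If $R>r$ and $T\le t$, then every wave lies in $B(o,r^2)$ and some wave leaves $B(o,r)$. By \eqref{e:waves} and Proposition \ref{p:ball}, outside an event of probability $Cr^22^{-k}$ this wave contains a ball $Q_w=B(w,\rho)$ with $w\in B(o,r)$. Lemma \ref{l:last} then gives $b_{Q_w}(w,\eta')\le t$. Since $\eta'$ has law $\nu_V$,
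\begin{equation}\label{e:union}
\nu_V(R>r,\ T\le t)\le Cr^22^{-k}+\sum_{w\in B(o,r):\,Q_w\subset V}\nu_V\big(b_{Q_w}(w,\cdot)\le t\big).
\end{equation}

Fix $w$ in this sum. By Lemma \ref{l:held}, its term is the probability that the branch from $w$ leaves $\past(Q_w)$ within $t$ steps. As $Q_w\subset\past(Q_w)$, this requires $\sU_V$ to contain a path in $Q_w$, with at most $t$ edges, from $w$ to $B(w,\rho-1)^c$. That event is increasing, so we can replace $\sU_V$ by $\sU$. By Theorem \ref{t:bm}(a) its probability is at most
$$ C\exp\big(-c(\rho^{5/4}/t)^{2/3}\big)\le C\exp\big(-c(\lam k^{-5/4})^{2/3}\big)\le Ce^{-c\lam^{4/11}}. $$
Substituting this into \eqref{e:union} proves \eqref{e:fast}. \qed

We next pass to infinite domains. Each of the events $\{R\le r\}$, $\{T\le t\}$, $\{|\Av|<n\}$ and $\{S<n\}$ depends on only finitely many heights. On each of them the avalanche is the same in all sufficiently large finite volumes. Bounds on these events, and the bounds \eqref{e:fast} and \eqref{e:slow}, therefore carry over to the measures $\nu$ of Theorems \ref{t:wedge} and \ref{t:plane}.

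Let $\cal B$ be the event that $R<\infty$ and at least one of the inequalities
$$ R^{5/4}(\log R)^{-3}\le T\le NR^{5/4}(\log R)^2 $$
fails. On $\{\rho<R\le2\rho\}$ we apply \eqref{e:fast} at radius $\rho$ with $\lam=2^{-5/4}(\log\rho)^3$, and \eqref{e:slow} at radius $2\rho$ with $\lam=2^{-5/4}(\log\rho)^2$. Summing over $\rho=2^jr$, $j\ge0$, gives for large $r$
\begin{equation}\label{e:bad}
\nu({\cal B},\ R>r)\le C\exp\big(-c(\log r)^{12/11}\big).
\end{equation}

\medskip\noindent{\bf Proof of Theorem \ref{t:wedge}. }
By monotonicity it is enough to consider large $r$, $n$ and $t$. Let $V=W_\al\cap B(0,L)$. This set is simply connected, and $g_V$ increases to $g_{W_\al}$ as $L\to\infty$. By Lemma \ref{l:N} we have $N\le N_0$, where $N_0$ depends only on $o$ and $\al$. Combining \eqref{e:waves}, Proposition \ref{p:radius} and Lemma \ref{l:green},
\begin{equation}\label{e:Rup}
\nu_V(R>r)\le Cr^{-p}.
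\end{equation}
Since $|\Av|\le S\le N_0(2R+1)^2$, this gives the upper bounds in \eqref{e:wsize}.

For the lower bounds let $r>|o|$, and set
$$ Z=\{x:2r\le|x|\le3r,\ \al/4\le\arg x\le3\al/4\},\qquad Y=|\Av\cap Z|. $$
Then $|Z|\asymp r^2$, and $Y>0$ implies that $R>r$. As $u\le N_0$, \eqref{e:dhar} and Lemma \ref{l:green} give, for large $L$,
$$ \bE_{\nu_V}Y\ge N_0^{-1}\sum_{x\in Z}g_V(o,x)\ge cr^{2-p}. $$
On the other hand, for $\delta>0$,
$$ \bE_{\nu_V}Y\le\delta r^2\,\nu_V(R>r)+|Z|\,\nu_V(Y\ge\delta r^2). $$
By \eqref{e:Rup} we can fix $\delta$ so small that $\nu_V(Y\ge\delta r^2)\ge cr^{-p}$. On this event $R>r$ and $|\Av|\ge\delta r^2$. Letting $L\to\infty$ completes the proof of \eqref{e:wsize}.

Now let $M$ be a large constant. Take $\lam=(M\log t)^{11/4}$ and $r=(\lam t)^{4/5}$ in \eqref{e:fast}. This gives
$$ \nu(T>t)\ge\nu(R>r)-Cr^2t^{-cM}, $$
and so the lower bound in \eqref{e:wtime}. Take instead $\lam=M\log t$ and $r=(t/(\lam N_0))^{4/5}$ in \eqref{e:slow}. This gives
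$$ \nu(T>t)\le\nu(R>r)+Cr^4t^{-cM}, $$
and so the upper bound. Finally $R<\infty$ almost surely by \eqref{e:wsize}, and \eqref{e:wz} follows from \eqref{e:bad}, \eqref{e:wsize} and $N\le N_0$. \qed

\noindent{\bf Proof of Theorem \ref{t:plane}. }
By \cite{BR}, $R<\infty$ almost surely. The first assertion follows on dividing \eqref{e:bad} by \eqref{e:bhj}. For the second, take $\lam=(\log t)^3$ and $r=(\lam t)^{4/5}$ in \eqref{e:fast}. Then $\nu(T>t)\ge\nu(R>r)-C\exp(-c(\log t)^{12/11})$, and we apply \eqref{e:bhj} again. \qed

\begin{remark}{\rm
The angle of the wedge enters only through Lemma \ref{l:green}. In the whole plane the argument breaks down at Lemma \ref{l:N}. What remains is the bound $\bE_\nu(N;R\le r)\le C\log r$, which follows from \eqref{e:waves} and Lemma \ref{l:mono}. If $\nu(r<R\le2r)=r^{-a+o(1)}$, then this bound and Theorem \ref{t:main} show that a typical avalanche of radius $r$ lasts between $r^{5/4-o(1)}$ and $r^{5/4+a+o(1)}$ steps.
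}\end{remark}

\noindent{\bf Proof of Theorem \ref{t:high}. }
Lemmas \ref{l:held}--\ref{l:waves} hold on $\bZ^d$, with $4$ replaced by $2d$ and $3$ by $2d-1$. We use two estimates for the wired uniform spanning forest of $\bZ^d$, proved in \cite{Hu} for $d\ge5$ and in \cite{HS} for $d=4$. For $n\ge2$:

\smallskip
(i) the past of $0$, which is finite, has height at least $n$ with probability at least $c/n$;

(ii) when $0$ is wired to infinity, the component of $0$ has height at least $n$ with probability at most $C(\log n)^C/n$.

\smallskip
Let $o=0$, let $V$ be a large box, and let $t$ be an integer. If $T>t$ then $\sum_j\min(T_j,t)\ge t$. So by Lemma \ref{l:waves},
$$ \nu_V(T>t)\le t^{-1}\sum_{n=0}^{t-1}\mu_V\big(\hgt(\sT)\ge n\big). $$
The total mass of $\mu_V$ is bounded, as $d\ge3$, and the normalized measure converges to the forest in (ii). Letting $V\uparrow\bZ^d$ gives the upper bound.

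For the lower bound take $Q=\{o\}$ and $P=P_Q(\eta')$. Every edge of $H_P$ to the sink starts at $o$. So, given $P$ and the other heights in $P$, the height $\eta'(o)$ is uniform on $\{\deg(o,P),\dots,2d-1\}$, and its value does not affect $b_Q$.

If $\eta'(o)=\deg(o,P)$ then $o$ has toppled. Otherwise $\eta$ would be $\eta'$ with one grain removed at $o$, and $P$ would be forbidden for $\eta$. Lemmas \ref{l:last} and \ref{l:held} therefore give
$$ \nu_V(T>t)\ge(2d)^{-1}\,\bP\big(\past(o)\text{ has height at least }t\text{ in }\sU_V\big). $$
The event that $\past(o)$ is a given finite tree depends on finitely many edges. So Fatou's lemma and (i) complete the proof. \qed

\end{document}
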